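\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\oO}{\mathcal{O}}
\newcommand{\nN}{\mathcal{N}}
\newcommand{\tT}{\mathcal{T}}
\newcommand{\tmu}{\widetilde{\mu}}
\newcommand{\oS}{\overline{S}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\DT}{DT}
\DeclareMathOperator{\Pic}{Pic}
\title[Torsion sheaves and the Denef--Moore formula]
{A sharp inequality for torsion sheaves and the Denef--Moore formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove Toda's conjecture on Donaldson--Thomas invariants of torsion sheaves, a mathematical form of the Denef--Moore formula, for every Calabi--Yau 3-fold of Picard number one. The Bayer--Macr\`i--Toda conjecture is not assumed. For an arbitrary Calabi--Yau 3-fold and ample divisor $H$, we prove all of Toda's conjecture except its vanishing statement in the classes $H$ and $2H$. The new ingredient is a sharp bound on $\ch_3$ of semistable two dimensional sheaves with arbitrarily singular support.
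\end{abstract}
\maketitle

\section{Introduction}
Donaldson--Thomas (DT) invariants \cite{Tho}, \cite{JS} are virtual counts of semistable sheaves on a Calabi--Yau 3-fold. Denef--Moore \cite{DM}, working on the Ooguri--Strominger--Vafa conjecture, argued that the counts of sheaves on ample divisors factor into curve counts when $\ch_3$ is close to its expected maximum. Toda \cite{To1} stated the maximum and the factorization as a conjecture. For Picard number one, he derived it from the conjectural inequality of Bayer--Macr\`i--Toda (BMT) \cite{BMT}. The purpose of this paper is to give an unconditional proof.

\subsection{Donaldson--Thomas invariants}
Throughout, $X$ is a smooth complex projective 3-fold with $\omega_X\cong\oO_X$ and $H^1(\oO_X)=0$, and $H$ is an ample divisor. For
\[
v=(0,mH,-\beta,-n)\in H^*(X,\mathbb Q),\qquad m\in\mathbb Z_{>0},
\]
let $\DT_H(v)$ be the invariant counting $H$-semistable sheaves with Chern character $v$, and put
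\[
\eta(v)=1+\frac{24}{m^3H^3}\left(n+\frac{(\beta\cdot H)^2}{2mH^3}\right).
\]
We write $I_{n,\beta}$ and $P_{n,\beta}$ for the invariants counting ideal sheaves of curves and stable pairs \cite{PT}.

\subsection{Conjecture}
Toda's identity of generating series, read coefficient by coefficient, is part (ii) below.

\begin{conj}[{\cite[Conjecture 1.1]{To1}}]\label{conj}
(i) If $\eta(v)<0$, then $\DT_H(v)=0$.

(ii) For each $\xi\ge1$ there are $\mu,\delta,m_0>0$ such that, whenever $m>m_0$ and $\eta(v)<\mu/m^\xi$,
\begin{equation}\label{DM}
\DT_H(v)=\sum_{v_1+v_2=v}(-1)^{\chi(v_2,v_1)-1}\chi(v_2,v_1)\,
I_{n_2,\beta_2}P_{-n_1,\beta_1}.
\end{equation}
Here $v_i=(-1)^ie^{D_i}(1,0,-\beta_i,-n_i)$, and the sum is over $D_i\in\Pic(X)$ and $(\beta_i,n_i)$ with $\beta_i\cdot H<\delta m^{2-\xi}$ and $|n_i|<\delta m^{3-\xi}$.
\end{conj}

\subsection{Main result}
\begin{thm}\label{main}
If $X$ has Picard number one, then Conjecture \ref{conj} is true. For arbitrary $(X,H)$, part (ii) is true, and part (i) is true for all $m\ge3$.
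\end{thm}

The first sentence removes both conjectural hypotheses from \cite[Theorem 1.5]{To1}. The vanishing is a consequence of the following inequality, which is an equality for $\oO_D$ with $D\in|mH|$.

\begin{thm}\label{ineq}
Let $E$ be a slope semistable sheaf with $\ch(E)=v$. Then $\eta(v)\ge0$, that is,
\[
\ch_3(E)\le\frac{m^3H^3}{24}+\frac{(H\ch_2(E))^2}{2mH^3},
\]
in each of the following cases: (a) $m\ge3$; (b) no component of the support of $E$ is uniruled; (c) $X$ has Picard number one.
\end{thm}

We do not settle Conjecture \ref{conj} (i) for $m=1,2$ when the Picard number is at least two.

Toda checked the inequality for sheaves on a smooth member of $|mH|$, and in a local model \cite[Remark 3.4, Theorem 4.3]{To1}. Feyzbakhsh \cite{Fey} extended his main theorem, in a slightly modified form, to any Picard number. She assumes a form of the BMT inequality which is known in some examples, such as the quintic \cite{Li}. Recently Li--Liu--Perry--Zhao \cite{LLPZ} proved the BMT inequality with an error term on every 3-fold; see also Rekuski \cite{Rek}. This gives the inequality of Theorem \ref{ineq} up to an error $C(X,H)m$. The preprint \cite{OAI} removes the error at large volume, which gives it for $m$ beyond a threshold depending on $(X,H)$. Our threshold is $3$ for every $X$ and every ample $H$, and there is none in Picard number one.

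Theorem \ref{ineq} is the main contribution, and its proof does not use tilt stability. Part (ii) follows by putting the inequality of \cite{LLPZ} into the wall-crossing arguments of \cite{To1} and \cite{Fey}.

\subsection{Outline of the proof}
We reduce modulo a large prime $p$ and study the Frobenius pull-back $F^*E$. The use of the canonical connection to control its instability goes back to \cite{SB}, \cite{Lan}, \cite{Sun}, and Frobenius pull-backs are also used in \cite{LLPZ}, \cite{OAI}. For a torsion sheaf, we show that only the derivative normal to the support matters as $p\to\infty$. The instability is then bounded by an invariant $\kappa(S)$ of the components $S$ of the support, and the inequality follows when $\kappa(S)\le m$. Adjunction theory verifies this for $m\ge3$, up to an exception removed by integrality. For $m=1$ and Picard number one, a counterexample would have many sections but small degree. This forces the normalized support to be a scroll, which we exclude by a residue computation along the singular locus.

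\subsection{Plan of the paper}
Section \ref{sec:back} contains background material. Theorems \ref{ineq} and \ref{main} are proved in Section \ref{sec:proof}, apart from two elementary lemmas which are in Section \ref{sec:app}.

\section{Background}\label{sec:back}
We put $d=H^3$ and $h=\chi(\oO_X(H))=d/6+c_2(X)H/12$. As $c_2(X)H\ge0$, we have $h\ge1$.

\subsection{Slope stability}
For a two dimensional sheaf $G$, set
\begin{gather*}
r(G)=\frac{H^2\ch_1(G)}d,\quad \deg G=\frac{H\ch_2(G)}d,\quad
\mu_H(G)=\frac{\deg G}{r(G)},\\
q(G)=\frac{\ch_3(G)}d-\frac{(\deg G)^2}{2r(G)}.
\end{gather*}
Semistability of sheaves refers to $\mu_H$ from now on. Theorem \ref{ineq} asserts that $q(E)\le m^3/24$.

The number $q$ is unchanged by twisting with $H$. For pure $G$, let $G^D=\mathcal Ext^1(G,\oO_X)$. Then $G^{DD}/G$ has finite length, $q(G)\le q(G^{DD})=q(G^D)$, and $h^2(G)=h^0(G^D)$. If $G$ has a filtration with two dimensional factors $Q_i$, then
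\begin{equation}\label{variance}
q(G)=\sum q(Q_i)+\frac12\sum r(Q_i)\bigl(\mu_H(Q_i)-\mu_H(G)\bigr)^2.
\end{equation}
If $\ch_1(G)=mH$, then $j=H\ch_2(G)$ lies in $m^2d/2+\mathbb Z$, and
\begin{equation}\label{RR}
\chi(G)=d\,q(G)+\frac{j^2}{2md}+\frac{m\,c_2(X)H}{12}.
\end{equation}
Comparing with the class $[\oO_X]-[\oO_X(-mH)]$, we get
\begin{equation}\label{int}
d\left(q(G)-\frac{m^3}{24}\right)\in\mathbb Z+\frac{m^4d^2/4-j^2}{2md}.
\end{equation}

\subsection{Singular surfaces}\label{surf}
Let $S\subset X$ be a prime divisor and $\nu\colon\oS\to S$ its normalization. We omit $\nu^*$ for divisors. Let $\Delta=S-K_{\oS}$ be the conductor and $R$ the ramification divisor of $\oS\to X$. A general transversal slice of $S$ along a singular curve is a plane curve germ. A branch of multiplicity $l$ has coefficient $l-1$ in $R$. Its coefficient in $\Delta$ is twice its delta invariant plus its intersection number with the other branches, hence at least $l(l-1)$. Thus $2R\le\Delta$. Put
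\[
a=H^2S,\quad k=\frac{HS^2}a,\quad \gamma=\frac{H\Delta}a,\quad
\rho=\frac{HR}a,\quad \tau=\gamma-k=-\frac{HK_{\oS}}a.
\]
The Hodge index theorem gives $k\le a/d=r(\oO_S)$, and Riemann--Roch gives $ak\equiv a\pmod 2$. Also $\tau=1+(2-2g)/a$, where $g\ge0$ is the sectional genus of $(\oS,H)$. We define
\begin{equation}\label{kappa}
\kappa(S)=\tau+\frac{\gamma\rho}{\gamma+\rho}\le\frac{k+4\tau}3,
\end{equation}
with $\kappa(S)=\tau$ if $\gamma=0$.

Let $Y$ be the minimal resolution of $\oS$. By the classification of extremal rays, either $K_Y+H$ is nef, or $(Y,H)$ is $(\mathbb P^2,\oO(1))$ or $(\mathbb P^2,\oO(2))$, or $Y$ is a $\mathbb P^1$-bundle whose fibre $\ell$ has $H\ell=1$. If $g=0$, the first case does not occur and $Y$ is rational.

We call a sheaf \emph{thin} if it is a non-zero torsion free sheaf on a prime divisor. For $Q$ thin on $S$, let
\[
\tmu(Q)=\frac{H\cdot c_1(\nu^*Q/\text{torsion})}{a\cdot\operatorname{rank}Q}.
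\]
This is additive under tensor products modulo torsion, and does not decrease under generically bijective maps. The cokernel of $Q\to\nu_*(\nu^*Q/\text{torsion})$ is killed by the conductor, so Riemann--Roch gives
\begin{equation}\label{compare}
\tau/2-\gamma\le\mu_H(Q)-\tmu(Q)\le\tau/2.
\end{equation}
Let $\nN$ be the image of $T_X\to\oO_S(S)$. Since $T_X\cong\Omega^2_X$, its pull-back modulo torsion has class $K_{\oS}-R$. Thus $\tmu(\nN)=-\tau-\rho$.

\begin{lem}\label{nakano}
(i) Let $L$ be zero or ample, with $S+L$ ample. Then $H^0(\oO_{\oS}(R-S-L))=0$.

(ii) If $g=0$ and $S\equiv H$, then $\kappa(S)\le(5d+7)/(3d+1)$.
\end{lem}
\begin{proof}
(i) Twisting $\oO(R-K_{\oS})\subset\nu^*\Omega_X$ by $-\Delta$ embeds $\nu_*\oO(R-S)$ in $\Omega_X|_S$. We have $H^0(\Omega_X(-L))=0$, and $H^1(\Omega_X(-S-L))=0$ by Akizuki--Nakano vanishing. Hence $H^0(\Omega_X|_S(-L))=0$.

(ii) Here $\tau=1+2/d$ and $\gamma=2+2/d$, so it suffices to show $HR\le d-1$. If $\oS$ is a plane or a cone, this follows from (i) with $L=0$. Otherwise $\oS$ is a smooth rational scroll, $\Delta\ell=3$ and $R\ell\le1$. If $R\ell=1$, then $R-S\sim(HR-d)\ell$ and (i) applies again. If $R\ell=0$, then $2HR\le H\Delta-3=2d-1$, because the horizontal part of $\Delta$ has degree at least $3$.
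\end{proof}

\subsection{Tilt stability}\label{tilt}
This is needed only in Subsection \ref{wall}. For $\alpha>0$ and $\ch^b=e^{-bH}\ch$, tilt stability \cite{BMT} is defined by the slope
\[
\nu_{\alpha,b}=\frac{H\ch_2^b-\alpha^2d\ch_0/2}{H^2\ch_1^b}.
\]
A semistable object of slope zero satisfies $H^2\ch_1^b\ge\alpha d\,|\ch_0|$ by \cite[Corollary 7.3.2]{BMT}. If it has rank zero, then by \cite[Theorem 1.1]{LLPZ}
\begin{equation}\label{LLPZ}
\ch_3^b\le\left(\alpha^2/6+C(X,H)\right)H^2\ch_1.
\end{equation}
The Joyce--Song wall-crossing formula holds for tilt stability; see \cite[Section 4]{FT} and \cite[Section 2]{Fey}. The moduli stacks are of finite type by \cite[Proposition 3.7, Remark 3.8]{To1}, and the Behrend function identities are proved in \cite{To2}.

\section{Proof of Theorem \ref{main}}\label{sec:proof}
\subsection{Reduction modulo $p$}
Our first aim is the following bound.

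\begin{thm}\label{frob}
Let $E$ be a semistable two dimensional sheaf with $r(E)=m$. Suppose that $m'\ge m$, and that $m'\ge\kappa(S)$ for each component $S$ of its support. Then $q(E)\le mm'^2/24$.
\end{thm}

Let $Z$ be the reduced support of $E$, and let $\tT=\ker(T_X\to\oO_Z(Z))$. Choose $c$ such that $\tT(cH)$ is globally generated. We spread out these data, and those of Subsection \ref{surf} for the components of $Z$, over a finitely generated $\mathbb Z$-algebra. After shrinking the base, $E$ is semistable on each geometric fibre and all the numerical invariants are constant. We work on a sequence of fibres of characteristic $p\to\infty$, keeping the same notation. Implied constants do not depend on $p$.

Langer's theorem \cite[Theorem 4.4 and Addendum]{Lan} says that the semistable sheaves on these fibres with fixed $r$ and $\deg$, and with $\chi$ bounded below, form a bounded family. After twisting by multiples of $H$, it shows that
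\begin{equation}\label{langer}
q(Q)\le O(1)\quad\text{for thin semistable $Q$ of bounded rank on $Z$.}
\end{equation}

The absolute Frobenius $F$ of $X$ is flat and multiplies $\ch_i$ by $p^i$. So $F^*E$ is pure, $r(F^*E)=pm$ and $q(F^*E)=p^3q(E)$. It carries the canonical connection $\nabla$. The local rings of $X$ at generic points of $Z$ are discrete valuation rings, so a subquotient of $F^*E$ needs no more generators there than $E$ does. In particular, thin subquotients have bounded rank.

\subsection{Pull-backs of thin sheaves}
Let $Q$ be thin on a component $S$ of $Z$, with local equation $f$. Let $K_j\subset F^*Q$ be the kernel of $f^j$, for $0\le j\le p$. Each $\mathrm{gr}_j=K_{j+1}/K_j$ is thin, of the same rank as $Q$. Define a piecewise linear function $\psi_Q$ on $[0,1]$ by
\[
\deg K_j=p^2r(Q)\left(t\mu_H(Q)+\psi_Q(t)-\frac k2t(1-t)\right),\qquad t=j/p.
\]

\begin{lem}\label{thin}
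Take sheaves $Q$ of bounded rank, with $p\to\infty$. Along a subsequence, $\psi_Q$ and $\psi_Q'$ converge uniformly to $\psi$ and $\psi'$, where $\psi(0)=\psi(1)=0$, $0\le-\psi''\le\gamma+\rho$, and
\[
\psi'(0)-\psi'(1)=k-\lim\bigl(\tmu(Q)+\tmu(Q^D)\bigr).
\]
Moreover $\psi(t)\le(\kappa(S)+k)\,t(1-t)/2$.
\end{lem}
\begin{proof}
Multiplication by $f$ embeds $\mathrm{gr}_j$ in $\mathrm{gr}_{j-1}(S)$. For $s\in K_j$ and a vector field $\partial$, we have $f^j\nabla_\partial s=-j\,\partial(f)f^{j-1}s$. So $\nabla$ induces a generically bijective $\oO_X$-linear map $\nN\otimes\mathrm{gr}_{j-1}\to\mathrm{gr}_j$ for $0<j<p$. Hence
\[
-\tau-\rho\le\tmu(\mathrm{gr}_j)-\tmu(\mathrm{gr}_{j-1})\le k.
\]
The sheaf $\mathrm{gr}_{p-1}$ is the pull-back of $Q$ by the Frobenius of $S$, modulo torsion. Thus $\tmu(\mathrm{gr}_{p-1})=p\tmu(Q)$. Outside finitely many points, $\mathrm{gr}_0$ is dual to the last factor for $Q^D$, so $\mu_H(\mathrm{gr}_0)=-p\tmu(Q^D)+O(1)$. By (\ref{compare}), these facts give the convergence, the bounds on $\psi''$, and
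\begin{align*}
\psi'(0)&=k/2+\lim\bigl(\mu_H(Q^D)-\tmu(Q^D)\bigr)\le\gamma/2,\\
-\psi'(1)&=k/2+\lim\bigl(\mu_H(Q)-\tmu(Q)\bigr)\le\gamma/2.
\end{align*}

For the last claim we may assume $\gamma>0$. Put $J=\gamma+\rho$ and $t_0=\rho/(2J)$, so that $\kappa(S)+k=\gamma(1+2t_0)=J-\rho^2/J$. For $t\le t_0$ we have $\psi(t)\le\gamma t/2\le\gamma(1+2t_0)t(1-t)/2$, and the case $t\ge1-t_0$ is symmetric. The function $\psi-Jt(1-t)/2$ is convex, and is at most $-\rho^2/(8J)$ at $t_0$ and $1-t_0$. So between these points it is at most $-\rho^2/(8J)\le-(\rho^2/J)\,t(1-t)/2$.
\end{proof}

Fix a filtration of $E$ with thin factors of rank one. By Lemma \ref{thin}, it yields a filtration of $F^*E$ with thin rank one factors of slope $O(p)$. Therefore all Harder--Narasimhan slopes of $F^*E$ are $O(p)$.

\subsection{Instability of $F^*E$}
In this subsection and the next, we measure slopes of subquotients of $F^*E$ using
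\[
\deg_0G=\deg G-p\mu_H(E)r(G).
\]
Put $\Pi(u)=m'u(m-u)/(2m)$.

\begin{prop}\label{instab}
Uniformly for subsheaves $G\subset F^*E$, we have
\[
\deg_0G\le p^2\,\Pi(r(G)/p)+o(p^2).
\]
\end{prop}
\begin{proof}
First suppose that $G$ is saturated and preserved by $\tT$. At a generic point of $Z$, choose \'etale coordinates $f,y_1,y_2$, where $f$ is a uniformizer, and let $M$ be the stalk of $E$. Then
\[
F^*M=\bigoplus_{0\le i,b_1,b_2<p}f^iy_1^{b_1}y_2^{b_2}\otimes M
\]
is the eigenspace decomposition for $f\partial_f$, $y_1\partial_{y_1}$, $y_2\partial_{y_2}$. Since $y_1,y_2$ are units, the stalk of $G$ is $\bigoplus f^iy_1^{b_1}y_2^{b_2}\otimes M_i$ for submodules $M_0\subset\dots\subset M_{p-1}$ of $M$. Let $E_i\subset E$ be the saturated subsheaf with these generic stalks. Put $E_{-1}=0$, $E_p=E$ and $r_i=r(E_i/E_{i-1})$.

Refine $E_\bullet$ to a filtration with thin factors; their number is bounded. If $Q$ is a factor between $E_{i-1}$ and $E_i$, the induced factor of $G$ is contained in $K_{p-i}\subset F^*Q$, with generic equality. Lemma \ref{thin} and summation by parts give
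\[
\deg_0G\le p\sum_{i=0}^{p-1}\bigl(\deg E_i-\mu_H(E)r(E_i)\bigr)
+\frac{m'}2\sum_{i=0}^pr_i\,i(p-i)+o(p^2).
\]
The error is uniform, since the lemma applies to every sequence of such $Q$. The first sum is non-positive because $E$ is semistable. As $\sum r_i=m$ and $\sum r_i(p-i)=r(G)$, Jensen's inequality bounds the second term by $p^2\Pi(r(G)/p)$.

Next fix $s\in\mathbb R$, and let $G^0$ be the part of the Harder--Narasimhan filtration with slopes at least $s$. It maximizes $\deg_0-sr$ among subsheaves. Let $G^{i+1}$ be the saturation of $G^i+\nabla_{\tT}G^i$. The map $\tT\otimes G^i\to F^*E/G^i$ is $\oO_X$-linear, so $G^{i+1}/G^i$ is generically a quotient of a sum of copies of $G^i(-cH)$. By induction, its Harder--Narasimhan slopes are at least $s-(i+1)c$.

This sequence stops after boundedly many steps. Indeed, let $N$ be the stalk of $\bigcup G^i$ at a generic point of $Z$. The dimension of $N/fN$ is bounded, and $\tT$ preserves $fN$. Once $G^i$ and $G^{i+1}$ have the same image in $N/fN$, the module $G^i+fN$ is preserved by $\tT$ and so equals $N$. Then $G^i$ has stalk $N$ by Nakayama's lemma.

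Thus for every $s$, the maximum of $\deg_0-sr$ is attained up to $O(p)$ by a saturated subsheaf preserved by $\tT$. For arbitrary $G$, take $s=p\,\Pi'(r(G)/p)$ and use the first case and the concavity of $\Pi$.
\end{proof}

\subsection{Filtrations with thin factors}
\begin{lem}\label{window}
Let $G$ be a pure subquotient of $F^*E$ whose thin subsheaves have slope at most $s$. Then $\deg_0G\le s\,r(G)+r(G)^2/2+O(r(G))$.
\end{lem}
\begin{proof}
For an effective divisor $A$, let $G[A]=\ker(G\to G(A))$. For a component $S$ and $j\ge0$, the rank of $G[(j+1)S]/G[jS]$ is non-increasing in $j$. List the pairs $(S,j)$ of positive rank by decreasing rank, breaking ties by increasing $j$. Let $S_1,S_2,\dots$ be the resulting components and $\lambda_1\ge\lambda_2\ge\cdots$ the ranks. Put $A_l=S_1+\dots+S_l$.

The sheaves $G[A_l]$ filter $G$. The factor $G[A_l]/G[A_{l-1}]$ has rank $\lambda_l$ and embeds in $G[S_l](A_{l-1})$. With $D_i=\sum_{\lambda_l\ge i}S_l$, we get
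\[
\deg_0G-s\,r(G)\le\frac1d\sum_l\lambda_lHA_{l-1}S_l
=\frac1{2d}\sum_{i\ge1}HD_i^2+O(r(G)).
\]
Now $\sum D_i=\ch_1(G)$, and $HD_i^2/d\le(H^2D_i/d)^2$ by the Hodge index theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{frob}]
Build a filtration $0=G_0\subset G_1\subset\cdots$ of $F^*E$ by taking $G_i/G_{i-1}$ to be a saturated thin subsheaf of $F^*E/G_{i-1}$ of maximal slope $s_i$. The factors are semistable of bounded rank. Let $\Phi_p$ be the piecewise linear function on $[0,m]$ with $\Phi_p(r(G_i)/p)=\deg_0G_i/p^2$. By (\ref{variance}) and (\ref{langer}),
\[
q(E)\le\frac12\int_0^m(\Phi_p')^2+O(p^{-2}).
\]

Lemma \ref{window} applies to each $G_l/G_{i-1}$ with $s=s_i$. Taking $l=i+1$ gives $s_{i+1}\le s_i+O(1)$. The first slope is at most $O(p)$ and the last is at least $-O(p)$, so all $s_i$ are $O(p)$. By Helly's theorem, a subsequence of $\Phi_p$ converges to a function $\Phi$, with $\Phi_p'\to\Phi'$ boundedly almost everywhere, and $\Phi''$ is a measure bounded above by a constant. For arbitrary $l$ the lemma gives, in the limit,
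\[
\Phi(u+w)\le\Phi(u)+w\Phi'(u)+w^2/2
\]
for almost all $u$ and all $0<w\le m-u$. Hence $\Phi''\le1$, and $\Pi+\Phi$ is concave. By Proposition \ref{instab}, $\Pi-\Phi\ge0$. Both functions vanish at $0$ and $m$, so
\[
\int(\Pi')^2-\int(\Phi')^2=-\int(\Pi-\Phi)(\Pi+\Phi)''\ge0.
\]
Finally, $\int(\Pi')^2=mm'^2/12$.
\end{proof}

\subsection{The case $m\ge3$}
\begin{proof}[Proof of Theorem \ref{ineq} (a), (b)]
Each component $S$ of the support has $k\le a/d\le m$. If $S$ is not uniruled, then $\tau\le0$. So (b) follows from (\ref{kappa}) and Theorem \ref{frob}. In general,
\begin{equation}\label{kg}
\kappa(S)\le\frac{k+4}3+\frac{8(1-g)}{3a}.
\end{equation}
Let $m\ge3$. Then $\kappa(S)\le m$ if $g\ge1$ or $a\ge4$. Suppose that $g=0$ and $a\le3$. By parity and the Hodge index theorem, either $ak\le a^2-2$, or $d=1$ and $S\equiv aH$.

In the first case (\ref{kg}) gives $\kappa(S)\le3$ for $a=2,3$. If $a=1$, then $(\oS,H)=(\mathbb P^2,\oO(1))$ and $k\in\{-3,-1\}$. For $k=-3$ we have $\Delta=0$. For $k=-1$ the divisor $S+H$ is nef, and Lemma \ref{nakano} (i) with $L=2H$ gives $R=0$. Either way $\kappa(S)=3$.

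In the second case $\kappa(S)\le10/3$, by Lemma \ref{nakano} (ii) for $a=1$ and by (\ref{kg}) for $a=2,3$. So Theorem \ref{frob} proves (a) unless $m=3$ and $d=1$. There it gives $q(E)\le25/18<9/8+1/3$. Since $q(E)-9/8\in\frac13\mathbb Z$ by (\ref{int}), we get $q(E)\le9/8$.
\end{proof}

\begin{rmk}
A plane $S\subset X$ with $H|_S=\oO(1)$ has $\kappa(S)=3$, and $\oO_S$ attains equality in Theorem \ref{frob}. So that theorem alone cannot lower the threshold $3$.
\end{rmk}

\subsection{Sheaves of rank one}\label{rankone}
Until the end of Subsection \ref{scroll}, $X$ has Picard number one. The inequality depends only on the class $mH$, so we may assume that $H$ is primitive and $m\le2$.

Suppose that $E$ has rank one on a prime divisor $S\equiv mH$, and that $q(E)>m^3/24$. We may assume $E=E^{DD}$. Put
\begin{gather*}
\sigma=1-\frac{\tmu(E)+\tmu(E^D)}m,\qquad J=\frac{\gamma+\rho}m,\\
\Theta(\sigma,J)=\frac{\sigma^3}{48}
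\left(\frac{(J-2)(3J-2)}{J^2}-\frac{3(2-\sigma)^2}{\sigma^2}\right).
\end{gather*}
Apply (\ref{variance}) and (\ref{langer}) to the filtration $K_\bullet$ of $F^*E$. With $\psi$ as in Lemma \ref{thin} and $\phi=\psi/m$, we obtain
\[
\frac{2q(E)}{m^3}\le\int_0^1\left(\phi'+t-\frac12\right)^2
=\frac1{12}+\int(\phi')^2-2\int\phi.
\]
Here $0\le-\phi''\le J$ and $-\int\phi''=\sigma$. Lemma \ref{var} gives
\begin{equation}\label{theta}
\sigma>1,\qquad J>2,\qquad 0<\frac{2q(E)}{m^3}-\frac1{12}\le\Theta(\sigma,J).
\end{equation}

Twist $E$ so that $0\le\tmu(E)<1$, and put
\[
E_1=E,\quad E_2=E^D(H),\quad \chi_i=\chi(E_i),\quad
e_i=a\tmu(E_i),\quad e=e_1+e_2.
\]
As $\sigma>1$, both $E^D$ and $E(-H)$ have $\tmu<0$, so they have no sections. Hence $h^0(E_i)\ge\chi_i$, and $\chi_i>0$ by (\ref{RR}). The $e_i$ are therefore non-negative integers, and $e=a(1+m-m\sigma)<a$.

Choose $V_i\subset H^0(E_i)$ of dimension $\chi_i$, and let $M_i$ be the moving part of the induced linear system on $Y$. Then $HM_i\le e_i$. If $V_i$ maps $Y$ onto a curve, then $M_i$ consists of at least $\chi_i-1$ fibres. If the image is a surface, then $e_i^2\ge aM_i^2\ge a(\chi_i-2)$. Since $e_i<a$, in all cases
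\begin{equation}\label{crude}
e\ge\chi_1+\chi_2-2.
\end{equation}

\begin{prop}
Theorem \ref{ineq} (c) holds for $m=2$.
\end{prop}
\begin{proof}
Suppose that every component of the support is numerically $H$. By (\ref{kg}) and Lemma \ref{nakano}, Theorem \ref{frob} applies with $m'=\max\{2,(5d+7)/(3d+1)\}$. This suffices for $d\ge5$. For $d=1,2,3,4$ it bounds $d(q(E)-1/3)$ by $5/12$, $31/98$, $21/100$, $53/507$. The least positive values allowed by (\ref{int}) are $3/4$, $1/2$, $1/4$, $7/16$. Hence $q(E)\le1/3$.

Otherwise $E$ has rank one on $S\equiv2H$. For a counterexample, (\ref{RR}) gives $\chi_i>2h\ge2$. So $e\ge4$ and $\sigma\le3/2-1/d$. Also $J\le3\gamma/4\le9/4+3/(4d)$. Then
\[
\frac{(J-2)(3J-2)}{J^2}\le J-2\le\frac14+\frac3{4d}
<\frac13+\frac4{3d}\le\frac{3(2-\sigma)^2}{\sigma^2},
\]
contrary to (\ref{theta}).
\end{proof}

\subsection{Numerical classes for $m=1$}
Let $E$ be a counterexample with $m=1$. Then Subsection \ref{rankone} applies, with $a=d$ and $\sigma=2-e/d$. Put $x=|\chi_1-\chi_2|$ and $\epsilon=2d(q(E)-1/24)$. By (\ref{RR}) and (\ref{theta}),
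\begin{equation}\label{eps}
0<\epsilon=\chi_1+\chi_2-2h-x^2/d\le d\,\Theta(2-e/d,J).
\end{equation}
In particular $\chi_1+\chi_2\ge2h+1$ and $d>e\ge2h-1$.

\begin{lem}\label{c2}
The integer $Jd$ satisfies
\[
2d+1\le Jd\le\min\{3d+3,\ 12h+1-d/3\}.
\]
In particular $d\le36h/7$.
\end{lem}
\begin{proof}
We have $2<J\le3\gamma/2$ and $\gamma=1+\tau\le2+2/d$. For the remaining bound, note that $T_X$ is stable. Indeed, by Yau's theorem it is a sum of parallel stable subbundles, and two summands would give $h^{1,1}\ge2$. So its subsheaves of rank one or two have $c_1\le-H$. Hence $\tT=\ker(T_X\to\nN)$, which has $c_1\equiv-H$, is stable. The Bogomolov inequality reads
\[
-c_2(X)H-d\mu_H(\nN)=H\ch_2(\tT)\le d/6.
\]
By (\ref{compare}), $\mu_H(\nN)\le-\rho-\tau/2$. Thus
\[
12h-2d=c_2(X)H\ge d(J-\gamma/2-2/3)\ge d(J-5/3)-1.\qedhere
\]
\end{proof}

\begin{lem}\label{num}
We have $h\ge3$, $\chi_i\ge2$, and
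\[
5\le e<\min\{5h/2,\ 3d/4\},\qquad \chi_1+\chi_2\ge(4e+7)/5.
\]
\end{lem}
\begin{proof}
Where it is positive, $\Theta$ increases with $J>2$ and with $\sigma\le2$. For $h\le2$, substitute $e=2h-1$ and the largest value of $Jd$ allowed by Lemma \ref{c2} into (\ref{eps}):
\[
\begin{array}{c|cccc|ccccccc}
h&1&1&1&1&2&2&2&2&2&2&2\\
d&2&3&4&5&4&5&6&7&8&9&10\\
Jd\le&9&12&11&11&15&18&21&22&22&22&21\\\hline
100\,\epsilon\le&16&33&25&10&2&16&30&37&33&25&1
\end{array}
\]
On the other hand $\epsilon=2(\min\chi_i-h)+x(d-x)/d$, and $x<d$ by (\ref{crude}). If $\min\chi_i\ge h$, then $\epsilon\ge1/2$, which the table excludes for $h\le2$.

If $\min\chi_i=1<h$, then $8(h-1)<d\le36h/7$. So $h=2$ and $d\in\{9,10\}$. For $d=10$ we have $\epsilon\ge1/10$, against the table. For $d=9$ we have $x\in\{4,5\}$, $\epsilon=2/9$ and $e\ge4$, whereas $9\,\Theta(14/9,22/9)<1/9$. This proves $h\ge3$ and $\chi_i\ge2$.

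Now $e\ge5$, $d\ge6$ and $J\le7/2$. Since $\Theta(5/4,7/2)<0$, we get $e<3d/4$. Next suppose that $e/d\ge\frac{10}{49}(J+\frac13)$. Then $\Theta$ is positive at $\sigma=2-\frac{10}{49}(J+\frac13)$, which means that
\[
15030J^3-95397J^2+178352J-80656<0.
\]
But on $J\ge2$ this cubic has its minimum near $2.837$, where it exceeds $700$. Hence $e<\frac{10}{49}(12h+1)$ by Lemma \ref{c2}. This gives $e\le7$ for $h=3$, and $e<5h/2$ for $h\ge4$. So $2e\le5h-1$, and the last inequality follows from $\chi_1+\chi_2\ge2h+1$.
\end{proof}

\begin{lem}\label{ruled}
The surface $Y$ is a $\mathbb P^1$-bundle $\pi\colon Y\to B$ with $H\ell=1$. Both $M_i$ are sums of fibres, and one of the $V_i$ maps $B$ birationally onto its image.
\end{lem}
\begin{proof}
We first show that some $V_i$ maps $Y$ onto a curve, with general fibre of degree one. Otherwise each $i$ satisfies one of
\[
\text{(A)}\quad e_i\ge2(\chi_i-1),\qquad
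\text{(B)}\quad \chi_i\ge3,\ \ e_i\ge\sqrt{4e(\chi_i-2)/3}.
\]
Put $y=(4e-13)/5$. If both satisfy (A), then $e\ge4h-2>5h/2$. If both satisfy (B), the two integers $\chi_i-2$ have sum at least $\max\{3,y\}$, so $e^2\ge(4e/3)(y+2\sqrt2)>e^2$. In the mixed case, $e\ge2s+\sqrt{4et/3}$ with $s,t\ge1$ and $s+t\ge y+1$. The right side is concave and increasing, so it is smallest at $(s,t)=(1,y)$ or $(y,1)$. Both values exceed $e$ when $e\ge5$. All three cases are impossible.

Say $V_1$ has general fibre $\Lambda$ with $H\Lambda=1$. Then $\Lambda^2=0$ by the Hodge index theorem, so $(K_Y+H)\Lambda$ is odd. Theorem \ref{frob} and (\ref{kappa}) give $\tau>1/2$. If $K_Y+H$ were nef, the Hodge index theorem would give
\[
d\le d\,(K_Y+H)\Lambda\le2\bigl((K_Y+H)H\bigr)(H\Lambda)=2(1-\tau)d<d.
\]
As $d>4$, it follows that $Y$ is a $\mathbb P^1$-bundle with $H\ell=1$. Its intersection form is
\begin{equation}\label{form}
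AA'=(A\ell)(HA')+(A'\ell)(HA)-(A\ell)(A'\ell)\,d.
\end{equation}
This forces $\Lambda\ell=0$, so $\Lambda$ is a fibre of $\pi$.

Suppose that $M_2\ell>0$. Since $M_2^2\ge0$ and $HM_2<d$, (\ref{form}) gives $M_2\ell=1$ and $HM_2=(d+M_2^2)/2$. Also $M_2^2\ge\chi_2-2$, because $\chi_2=2$ if the image is a curve. Then
\[
e\ge\frac{d+\chi_2-2}2+\chi_1-1\ge\frac d2+h-\frac12>\frac{2e}3+h-\frac12.
\]
So $e>3h-3/2\ge5h/2$, a contradiction.
\end{proof}

\subsection{Exclusion of scrolls}\label{scroll}
The pairing $E_1\otimes E_2\to\oO_S(S+H)$ maps $V_1\otimes V_2$ onto a space $U$ of sections. Take a general $u\in U$. By Lemma \ref{ruled}, $W=U/u$ is a subspace of $\mathbb C(B)$ which generates this field. It defines a linear series of degree at most $e$. Put $N=\dim W$. By Lemma \ref{vosper},
\begin{equation}\label{alt}
N\ge2h+1,\quad\text{or}\quad N=2h\text{ and $W$ is the series }|\oO_{\mathbb P^1}(2h-1)|.
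\end{equation}

\begin{proof}[Proof of Theorem \ref{ineq} (c)]
It remains to derive a contradiction from the counterexample with $m=1$.

\emph{Case 1: $\oS$ is a cone.} Let $\Gamma\subset Y$ be the contracted section, and filter the local ring of $S$ at its image by the order along $\Gamma$. All non-zero elements of $U$ have the same order, which is at most $(S+H)\ell=2$. So $U$ embeds in $\mathrm{gr}^0$, $\mathrm{gr}^1$ or $\mathrm{gr}^2$. Since $X$ is smooth, $l=\dim\mathrm{gr}^1\le3$ and $\dim\mathrm{gr}^2\le3-l+l(l+1)/2$. As $N\ge6$, we must have $l=3$, $N=6$ and $U\cong\mathrm{gr}^2=\mathrm{Sym}^2\mathrm{gr}^1$. The series $W$ then has even degree, while (\ref{alt}) says that its degree is $5$.

From now on $\oS=Y$. Since $\Delta\ell=3$ and $\operatorname{div}(u)\ell=2$, there is a horizontal component of $\Delta$ along which $u$ vanishes to order less than its coefficient in $\Delta$. Let $C\subset S$ be its image. Consider a general transversal slice of $S$ at a general point $z\in C$. Its branches correspond to the points of $\nu^{-1}(z)$. We call a branch horizontal or vertical according to the component of $\Delta$ through that point.

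\emph{Case 2: a horizontal branch is singular, or two points of $\nu^{-1}(z)$ lie on one fibre.} Since $\Delta\ell=3$, the slice is an ordinary cusp or a node. Its conductor is the maximal ideal, so $u$ does not vanish along $C$. The part $\Delta_1$ of $\Delta$ over $C$ has $\Delta_1\ell\ge2$.

In codimension one, $E_1\otimes E_2$ generates $\oO_Y(S+H-T)$ for an effective divisor $T$, and $e=2d-HT$. We have $T\le\Delta$, because at the generic point of any curve $E$ is isomorphic to a module between $\oO_S$ and $\nu_*\oO_Y$. So $T\le\Delta-\Delta_1$. This gives $T\ell\le1$ and $H\Delta_1\le e+2$.

The effective divisor $\operatorname{div}(u)-T$ has degree $e$, and contains at least $\chi_1+\chi_2-2$ fibres. It also has a horizontal component $\Gamma'$, which does not lie in $\Delta_1$. By Lemma \ref{num}, $H\Gamma'\le(e+3)/5$. Now $\Gamma'\Delta_1\ge0$ and (\ref{form}) give
\[
d\le\frac{e+2}2+\frac{e+3}5<\frac{4e}3,
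\]
against Lemma \ref{num}.

\emph{Case 3: the remaining case.} Let $j$ be the number of horizontal branches, and $j'$ the total multiplicity of the vertical ones. A horizontal branch is smooth and meets the others with multiplicity at most $3$, so $j+j'\le4$. We claim that for each $l\ge1$ there is an effective divisor $A$ on $B$, of degree at most $4l$, such that $W\to H^0(\oO_A)$ has cokernel of dimension at least $l$.

Let $\omega$ generate the dualizing module of the slice, and let $y$ be a general element of the maximal ideal. The form $u\omega$ has a pole on some horizontal branch. Multiply it by a power of $y$ to obtain a form $\theta$ whose poles on horizontal branches are simple, with at least one such pole. These poles project to a reduced divisor $A_z\ne0$ on $B$, of degree at most $j$, which moves with $z$.

The projection $\pi$ identifies each normalized vertical branch with a germ of $B$. So the polar divisor of $y^i\theta$ on the vertical branches is a divisor $Z_i$ on $B$, independent of the general point $z$. Let $i_0\ge0$ be the first index with $Z_{i_0}=0$. The $Z_i$ decrease strictly until then, and their degree drops by at most $j'$ at each step. Since $u$ and $z$ are general, the functions in $W$ are regular along $Z_0+A_z$. By Rosenlicht's description of the dualizing module,
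\begin{equation}\label{res}
\sum_{\text{branches}}\operatorname{Res}(wy^i\theta)=0\qquad(w\in W,\ i\ge0).
\end{equation}
If $l<i_0$, take $A=Z_{i_0-l}$ and the relations (\ref{res}) with $i_0-l\le i<i_0$. If $l\ge i_0$, take $A=Z_0+A_{z_1}+\dots+A_{z_l}$ for general $z_1,\dots,z_l$, and the relations with $i=0$ at these points. In both cases the $l$ relations are independent functionals on $H^0(\oO_A)$, and $\deg A\le(j+j')l$. This proves the claim.

For $l=1$, the claim excludes the second alternative in (\ref{alt}). So $N\ge2h+1$. For $l=\lfloor(N-1)/3\rfloor$, the elements of $W$ vanishing on $A$ form a space of dimension at least $N-\deg A+l\ge1$. Therefore
\[
e\ge N-1+l\ge2h+\lfloor2h/3\rfloor\ge5h/2,
\]
as $h\ge3$. This contradicts Lemma \ref{num}.
\end{proof}

\subsection{Wall-crossing of DT invariants}\label{wall}
Let $(X,H)$ be arbitrary again. If $\DT_H(v)\ne0$, there is a slope semistable sheaf of class $v$. So Theorem \ref{ineq} gives the statements on part (i) in Theorem \ref{main}, and the next proposition completes its proof.

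\begin{prop}
Conjecture \ref{conj} (ii) holds with $\delta=\mu d/2$, for every sufficiently small $\mu>0$.
\end{prop}
\begin{proof}
We follow \cite{To1} and \cite{Fey}. Fix a small $\varepsilon<1/(2d)$, then $\mu\ll\varepsilon$, and take $m\gg0$. Constants $C$ depend only on $(X,H)$. Put $\eta=\eta(v)$, $b=\mu_H(v)$ and $\alpha_0=m/2-\varepsilon$. Then $\nu_{\alpha,b}(v)=0$ for all $\alpha$. For $\alpha\gg0$ the semistable objects of class $v$ are the slope semistable sheaves. For $\alpha\le\alpha_0$ there are none, by (\ref{LLPZ}) and $\eta<\mu/m$.

At $\alpha\ge\alpha_0$, write $v$ as a sum of classes of semistable objects of slope zero. Their values of $H^2\ch_1^b/d$ sum to $m\le2\alpha+2\varepsilon$. Each value is at least $\alpha|\ch_0|$, and at least $1/d$ in rank zero. So if some rank is non-zero, there are exactly two summands, of ranks $\pm1$. A decomposition into several summands of rank zero is also impossible. Indeed, their direct sum would stay semistable down to a wall, where it would give a decomposition just excluded. In particular all slope semistable sheaves of class $v$ are stable.

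The summands of rank $\pm1$ have $H^2\ch_1^b/d<\alpha+1/d$. So the wall, a semicircle of radius $\alpha$, meets for each of them the vertical line $b'\in\frac1d\mathbb Z$ on which $H^2\ch_1^{b'}=1$. This is the least positive value, so the class has no wall on that line. As in \cite[Proposition 3.1]{Fey}, the semistable objects in these classes are stable, and are exactly the twisted ideal sheaves and the shifted duals of twisted stable pairs. The wall-crossing formula thus expresses $\DT_H(v)$ as in (\ref{DM}), but summed over the pairs whose wall has $\alpha\ge\alpha_0$.

We compare the two ranges of summation. Write $D_2=(b+c+m/2)H+L$ with $H^2L=0$. Put $|L|^2=-HL^2$, $B=H(\beta_1+\beta_2)$ and $N=|L|^2+B$. The conditions $v_1+v_2=v$ and $\nu_{\alpha,b}(v_i)=0$ give
\begin{gather}
mcd=H(\beta_2-\beta_1),\qquad \alpha^2=m^2/4+c^2-N/d,\label{w1}\\
\frac{\eta m^3d}{24}=\frac m2(N+c^2d)+L(\beta_2-\beta_1)+n_2-n_1.\label{w2}
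\end{gather}
In a non-zero term the $\beta_i$ are effective, so $|L(\beta_2-\beta_1)|\le C|L|B$. The quadratic genus bound for curves in projective space gives $n_2\ge-CB^2$ and $-n_1\ge-CB^2$.

If $\alpha\ge\alpha_0$, then $m/2\pm c\ge\alpha$ gives $|c|\le\varepsilon$, and so $N\le\varepsilon md$. For small $\varepsilon$ and large $m$, (\ref{w2}) then gives
\[
mN/4+|n_1|+|n_2|\le\eta m^3d/24.
\]
So the term lies in the range of (\ref{DM}). Conversely, a term in that range has $B<2\delta m$ and $|n_i|<\delta m^2$. Then (\ref{w1}) and (\ref{w2}) give $|c|\le C\mu$ and $N\le C\mu m$. Hence $\alpha\ge\alpha_0$.
\end{proof}

\section{Appendix}\label{sec:app}
\subsection{An inequality for concave functions}
\begin{lem}\label{var}
Let $\phi$ be a function on $[0,1]$ with $\phi(0)=\phi(1)=0$, $0\le-\phi''\le J$ and $-\int\phi''=\sigma$. If $I=\int(\phi')^2-2\int\phi$ is positive, then $\sigma>1$, $J>2$ and $I\le\Theta(\sigma,J)$.
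\end{lem}
\begin{proof}
Put $w=-\phi''$. From $I=\int\phi\,(w-2)$ we get $J>2$. The kernel $K(s,t)=\min\{s,t\}-st$ satisfies
\begin{equation}\label{green}
2K(s,t)\le s(1-s)+t(1-t).
\end{equation}
So $I=\iint Kww-\int t(1-t)w\le(\sigma-1)\int t(1-t)w$, and $\sigma>1$.

Let $s,t$ be independent random variables with density $w/\sigma$, mean $u$ and variance $V$. Put $D=\mathbb E|s-t|/2$. The same formula for $I$ reads
\[
I=\sigma(\sigma-1)u(1-u)-\sigma(\sigma D-V).
\]
If $x(y)$ is the quantile function, then $D=\int y(1-y)\,dx$ and $V=\iint K\,dx\,dx$. Since $w\le J$, we can write $dx=\lambda\,dy+\omega$, where $\lambda=\sigma/J$ and $\omega\ge0$ has mass at most $1-\lambda$. Hence
\[
\sigma D-V=\frac{\sigma\lambda}6-\frac{\lambda^2}{12}
+(\sigma-\lambda)\int y(1-y)\,\omega-\iint K\omega\omega
\ge\frac{\sigma\lambda}6-\frac{\lambda^2}{12}
\]
by (\ref{green}). Thus $I\le\sigma(\sigma-1)/4-\sigma^3(2J-1)/(12J^2)=\Theta(\sigma,J)$.
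\end{proof}

\subsection{Products of linear series}
The following known fact is a linear analogue of Vosper's theorem; compare \cite{BSZ}.

\begin{lem}\label{vosper}
Let $W_1,W_2$ be subspaces of the function field of a smooth projective complex curve, of finite dimensions $N_i\ge2$. Then $\dim W_1W_2\ge N_1+N_2-1$. If equality holds, there is a function $\varphi$ such that each $W_i$ has a basis $w_i,w_i\varphi,\dots,w_i\varphi^{N_i-1}$.
\end{lem}
\begin{proof}
Counting orders of vanishing at a point gives the inequality. Replacing $W_1$ by its hyperplane of elements of non-minimal order makes the product strictly smaller, so it preserves equality. Repeating this, we reach a subspace $w\langle1,\varphi\rangle$ with $\dim(W_2+\varphi W_2)=N_2+1$. Each of the successive conditions $\varphi w_2\in W_2$, $\varphi^2w_2\in W_2,\dots$ on $w_2\in W_2$ then has codimension at most one. This gives the basis of $W_2$. Now exchange the roles of $W_1$ and $W_2$, using a zero of $\varphi$ as the point. We reach the same ratio $\varphi$, and obtain the basis of $W_1$.
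\end{proof}

\end{document}
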